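# Stability Conditions and Anticanonical Curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the space of Bridgeland stability conditions on a complex del Pezzo surface is connected. For the projective plane, the whole space is therefore its principal component, as C. Li expected, and it is contractible. The proof deforms an arbitrary stability condition to one that is glued from exceptional objects with widely separated phases. These objects are found by comparing Harder–Narasimhan filtrations with slope stability on an anticanonical elliptic curve.

**Contents**

1. Introduction
2. Preliminaries on del Pezzo surfaces
3. Split stability conditions
4. Splitting off an exceptional object
5. Cone decompositions induced by the anticanonical curve
6. Proof of Theorem 3.4

Appendix A. Deforming the real part of the central charge

Appendix B. Objects with few deformations

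## 1. Introduction

Bridgeland [Bri07] showed that the stability conditions on a triangulated category form a complex manifold. His deformation theorem explores this manifold one component at a time. It is much harder to decide whether further components exist, because one has to control a stability condition about which nothing is assumed.

For curves the whole manifold is known [Oka06, Mac07]. On a variety with finite Albanese morphism, points are stable for every numerical stability condition [FLZ22]. Rekuski [Rek23] deduced that the stability manifold of such a surface is contractible.

On a rational surface, points can be unstable. Macrì [Mac07] studied the stability conditions that come from exceptional collections. Li [Li17] proved that the principal component for $\mathbb P^2$ consists of geometric and algebraic stability conditions and is contractible. He expected that there is no other component. Recent work constructs stability conditions on all smooth projective varieties [Li26], and moduli spaces for a distinguished component [LLL+26], but does not address other components. To our knowledge, connectedness was open for every del Pezzo surface, including $\mathbb P^2$.

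All stability conditions in this paper satisfy the support property with respect to the Grothendieck group. Our main result is the following (Theorem 3.4 is more precise).

**Theorem A.** *For every smooth complex del Pezzo surface $X$, the manifold $\operatorname{Stab}(D^b\mathrm{Coh}(X))$ is connected.*

Together with Li's theorem, this determines the stability manifold of the plane.

**Corollary.** *Every stability condition on $\mathbb P^2$ is geometric or algebraic, and $\operatorname{Stab}(D^b\mathrm{Coh}(\mathbb P^2))$ is contractible.*

We also obtain, for del Pezzo surfaces, the mass–Hom bound conjectured by Halpern-Leistner and Robotis [HLR25]. So every stability condition on such a surface has proper good moduli spaces (Corollary 3.6). We do not determine the homotopy type of the stability manifold for surfaces other than $\mathbb P^2$.

### 1.1. The relation to Lagrangian cobordisms

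Our starting point is Hensel's construction [Hen17] of stability conditions on the Fukaya category of cobordisms. An object there is an iterated cone of pieces indexed by heights. Hensel moves the phases at different heights far apart. The cone decomposition can then be refined and re-sorted into a Harder–Narasimhan (HN) filtration. A general theory of gluing had been developed earlier by Collins and Polishchuk [CP10].

We apply this construction with the members of an exceptional collection as the heights, and we call the result a *split* stability condition. We then show that split stability conditions are normal forms: every stability condition deforms to one of them.

Hensel's restriction and inclusion functors also have counterparts here. The mirror of $X$ is an elliptic fibration over the plane [AKO06], and restriction to a fibre corresponds to restriction to an anticanonical curve. This analogy is only motivation, and the proofs use no symplectic geometry.

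### 1.2. Strategy of the proof of Theorem A

We argue by induction over subcategories $\mathcal T$ generated by exceptional collections. Let $S$ be the Serre functor of $\mathcal T$. Suppose that an exceptional object $E$ is semistable and satisfies
$$\phi^+(SE)<\phi(E)+2. \tag{1.1}$$
Then the phase of $E$ can be raised until the stability condition is glued from $E$ and its orthogonal. This is done by changing only the real part of the central charge, as in [Li25].

The difficulty is to find $E$. We push a stable bundle on an anticanonical curve $C$ into $\mathcal T$ and study its HN filtration. Each step of the filtration produces a simple object on $C$. The phases of these simple objects never decrease, and they increase by less than $2$ in total. Hence the first or the last step is shorter than $1$, and a short step produces $E$. If no pushforward yields a short step, we obtain enough Ext-vanishing to find $E$ by Mukai's lemma.

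The idea of testing a decomposition by a cone on an anticanonical curve is due to Pirozhkov [Pir23], building on Addington [Add16]. They start from a semiorthogonal decomposition. Our main new observation is that the one-sided vanishing provided by a $t$-structure already suffices (Lemma 5.1).

### 1.3. Organization of the paper

Section 2 collects the facts we need about $X$ and $C$. In Section 3 we construct split stability conditions, state the main result and derive its consequences. Section 4 explains how to use an object satisfying (1.1). Section 5 analyses the HN filtrations of pushforwards from $C$, and Section 6 proves the main result. Two auxiliary statements are proved in the appendices.

## 2. Preliminaries on del Pezzo surfaces

Let $X$ be a smooth complex del Pezzo surface and $\mathcal D=D^b\mathrm{Coh}(X)$. All functors are derived. We write $\operatorname{Hom}^p(F,G)=\operatorname{Hom}(F,G[p])$, and $\hom^p$ for its dimension. The Euler form is $\chi$. In a semiorthogonal decomposition $\langle\mathcal B,\mathcal A\rangle$ we have $\operatorname{Hom}^*(\mathcal A,\mathcal B)=0$.

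### 2.1. Exceptional collections

**Theorem 2.1** (Kuleshov–Orlov [KO95]).

1. *For an exceptional pair $(E,F)$ in $\mathcal D$, the space $\operatorname{Hom}^*(E,F)$ is concentrated in at most one degree.*
2. *Every exceptional collection is contained in a full one.*
3. *Any two full exceptional collections are related by mutations and shifts.*

From now on $\mathcal T\subset\mathcal D$ is a non-zero subcategory generated by an exceptional collection, and $S$ is its Serre functor. By part (2) and mutation, both orthogonals of $\mathcal T$ are generated by exceptional collections. The same holds for
$$E^\perp=\{F\in\mathcal T\mid \operatorname{Hom}^*(E,F)=0\}$$
whenever $E\in\mathcal T$ is exceptional. It also holds for the image $\mathcal T^\vee$ of $\mathcal T$ under the duality $F\mapsto F^\vee=R\mathcal Hom(F,\mathcal O_X)$.

### 2.2. The anticanonical curve

Fix a smooth anticanonical curve $j:C\hookrightarrow X$. It is an elliptic curve, and its Euler form $\chi_C$ is skew-symmetric. Serre duality
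$$\operatorname{Hom}^p(V,W)\cong\operatorname{Hom}^{1-p}(W,V)^*$$
is given by a trace map $\operatorname{tr}$.

We equip $D^b(C)$ with slope stability and denote its phases by $\psi$. Two semistable objects have the *same slope* if their phases differ by an integer. An object $V$ is *simple* if $\operatorname{End}(V)=\mathbb C$. The following facts are standard consequences of [Ati57].

- The simple objects are the stable ones, namely the shifts of stable bundles and of skyscraper sheaves. They satisfy $\operatorname{Hom}^*(V,V)=\mathbb C\oplus\mathbb C[-1]$.
- Every object is the direct sum of its HN factors.
- For non-zero semistable $V$ and $W$, the number $\chi_C(V,W)$ has the sign of $\sin\pi(\psi(W)-\psi(V))$. If $0<\psi(W)-\psi(V)<1$, then $\operatorname{Hom}(V,W)\ne0$.
- The simple objects of any given slope represent uncountably many classes in $K_0(C)$.

### 2.3. Restriction and inclusion functors

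Let $\mathcal R=j^*|_{\mathcal T}:\mathcal T\to D^b(C)$. Its right adjoint $\mathcal I$ is $j_*$ followed by the right adjoint of $\mathcal T\subset\mathcal D$. The triangle $G(-C)\to G\to j_*j^*G$ and Serre duality give a long exact sequence
$$\operatorname{Hom}^p(F,G)\xrightarrow{\mathcal R}\operatorname{Hom}^p(\mathcal RF,\mathcal RG)\xrightarrow{\partial}\operatorname{Hom}^{1-p}(G,F)^*\to\operatorname{Hom}^{p+1}(F,G), \tag{2.1}$$
in which $\partial(g)(f)=\pm\operatorname{tr}(g\circ\mathcal Rf)$. In particular
$$\chi(F,G)-\chi(G,F)=\chi_C(\mathcal RF,\mathcal RG). \tag{2.2}$$

Since $C$ is ample, $\mathcal RF=0$ only if $F$ has finite support, and then $\chi(F,F)=0$. By (2.1), the restriction of an exceptional object is therefore simple.

Projecting the triangle above to $\mathcal T$ shows that the unit of the adjunction fits into a triangle
$$F\to\mathcal I\mathcal RF\to SF[-1]. \tag{2.3}$$
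Let $F\to\mathcal IV$ be a morphism with cone $B$, and let $M$ be the cone of its adjoint $\mathcal RF\to V$. The octahedral axiom gives a triangle
$$SF[-1]\to B\to\mathcal IM\to SF. \tag{2.4}$$

**Notation.** We write $TV$ for the cone of the counit $\mathcal R\mathcal IV\to V$, and we put $V^\dagger=(TV)^\vee[1]$. The functor $\mathcal I^\vee$ is the analogue of $\mathcal I$ for $\mathcal T^\vee$.

**Lemma 2.2.**

1. *On objects, $T$ agrees with an autoequivalence of $D^b(C)$. If $V$ is a shifted stable bundle, then $\psi(TV)<\psi(V)+2$.*
2. *For $F\in\mathcal T$ there is a natural isomorphism $\operatorname{Hom}(\mathcal IV,F)\cong\operatorname{Hom}(TV[-1],\mathcal RF)$. Hence $(\mathcal IV)^\vee\cong\mathcal I^\vee(V^\dagger)$.*

*Proof.* (1) If $\mathcal T=\langle E_1,\dots,E_n\rangle$, then $T$ is the composite $T_{\mathcal RE_1}\cdots T_{\mathcal RE_n}$ of spherical twists [AA13]. For $\mathcal T=\mathcal D$ we have $TV=V(-C)[2]$. Complete $(E_1,\dots,E_n)$ on the left to a full collection. Then $V(-C)[2]$ is obtained from $TV$ by further twists in simple objects.

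Such a twist $T_N$ never lowers the phase of a simple object $W$. If $N$ and $W$ have the same slope, then $T_NW\cong W$. Otherwise shift $N$ so that $\psi(W)-1<\psi(N)<\psi(W)$. Then $T_NW$ is an extension of copies of $N[1]$ by $W$, so its phase is at least $\psi(W)$. Since $C^2>0$, we get
$$\psi(TV)\le\psi(V(-C))+2<\psi(V)+2.$$

(2) Taking $F=\mathcal IV$ in (2.4) gives $\mathcal ITV\cong S\mathcal IV$. So
$$\operatorname{Hom}(\mathcal IV,F)\cong\operatorname{Hom}(F,\mathcal ITV)^*\cong\operatorname{Hom}(\mathcal RF,TV)^*\cong\operatorname{Hom}(TV[-1],\mathcal RF).$$
Dualizing gives the last assertion. ∎

## 3. Split stability conditions

### 3.1. Stability conditions and related notions

We follow the conventions of [Bri07]. A stability condition is written $\sigma=(Z,\mathcal P)$. The largest and smallest phases of the HN factors of $F$ are $\phi^\pm(F)$, and $m_\sigma(F)$ is the mass. The support property requires $\|[F]\|\le c\,|Z(F)|$ for all semistable $F$, for some constant $c$ and a norm on $K_0(\mathcal T)_{\mathbb R}$. The map $\sigma\mapsto Z$ is a local homeomorphism, and $\phi^\pm(F)$ depend continuously on $\sigma$.

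The dual $\sigma^\vee\in\operatorname{Stab}(\mathcal T^\vee)$ has slices $\mathcal P(-\phi)^\vee$ and central charge $F\mapsto\overline{Z(F^\vee)}$.

We call $\sigma$ *generic* if $Z$ maps any two linearly independent classes to $\mathbb R$-linearly independent complex numbers. Generic stability conditions are dense, and their duals are generic. For generic $\sigma$, the map $Z$ is injective on $K_0(\mathcal T)$. Moreover, the classes of any two semistable objects of equal phase are positive multiples of each other.

### 3.2. Construction of split stability conditions

Let $\mathcal T=\langle\mathcal B,\mathcal A\rangle$. Stability conditions on $\mathcal A$ and $\mathcal B$ are *separated* if $\operatorname{Hom}(B,A)=0$ for all semistable $A\in\mathcal A$ and $B\in\mathcal B$ with $\phi(A)\le\phi(B)+1$. The next lemma is a form of Hensel's construction.

**Lemma 3.1.** *For separated stability conditions, the slices $\mathcal P_{\mathcal A}(\phi)\oplus\mathcal P_{\mathcal B}(\phi)$ and the central charge $Z_{\mathcal A}\oplus Z_{\mathcal B}$ define a stability condition on $\mathcal T$. It depends continuously on the separated pair.*

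*Proof.* Semiorthogonality and separation give the required Hom-vanishing. Every object $F$ lies in a triangle $F_{\mathcal A}\to F\to F_{\mathcal B}$. Refine it by the two HN filtrations.

Suppose that a factor $B\in\mathcal B$ directly follows a factor $A\in\mathcal A$ with $\phi(A)\le\phi(B)$. The connecting map $B\to A[1]$ vanishes by separation. So the two factors can be exchanged, or merged if their phases agree. Finitely many such steps produce an HN filtration.

The support property and continuity follow from the description of the semistable objects as direct sums. ∎

We call this stability condition *glued*. A slicing contained in another slicing equals it. So the glued stability condition is the only one for which the semistable objects of $\mathcal A$ and $\mathcal B$ remain semistable with the same phases and central charges.

**Remark 3.2.** Let $\mathcal A=\langle E\rangle$ with $E$ exceptional, and let $E^\flat$ be the image of $E$ under the right adjoint of $\mathcal B\subset\mathcal T$. Separation then means
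$$\phi(E)>\phi^+(E^\flat)+1. \tag{3.1}$$
Consequently any path in $\operatorname{Stab}(\mathcal B)$, parametrized by $[0,1]$, can be glued with $E$ at a sufficiently large fixed phase. This gives a path in $\operatorname{Stab}(\mathcal T)$. Dually, if $\mathcal B=\langle E\rangle$, one glues with $E$ at a sufficiently small phase.

A stability condition is *split* for a full exceptional collection $(E_1,\dots,E_n)$ of $\mathcal T$ if it is obtained from the categories $\langle E_i\rangle$ by repeated gluing. It is specified by the masses and phases of the $E_i$. These are subject only to the inequalities
$$\phi(E_k)+p>\phi(E_i)+1\qquad\text{whenever } i<k \text{ and } \operatorname{Hom}^p(E_i,E_k)\ne0.$$
So the split stability conditions for a fixed collection form a non-empty connected set. The dual of a split stability condition is split.

The proof of the next lemma follows Macrì [Mac07].

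**Lemma 3.3.** *All split stability conditions on $\mathcal D$ lie in one connected component.*

*Proof.* By Theorem 2.1(3), it suffices to treat the mutation of one adjacent pair $(E,F)$. Apply Remark 3.2 to the other members of the collection, one at a time. It then suffices to join, inside $\operatorname{Stab}(\langle E,F\rangle)$, a split condition for $(E,F)$ to a split condition for the mutated pair.

If $\operatorname{Hom}^*(E,F)=0$, the two notions agree. Otherwise, by Theorem 2.1(1), we may shift so that $\operatorname{Hom}^*(E,F)$ lies in degree $1$. Let $h$ be its dimension. The extension closure of $E$ and $F$ is a heart of finite length with simple objects $E$ and $F$ [Mac07, Lemma 3.14]. Arbitrary values of $Z(E)$ and $Z(F)$ in the upper half-plane give a connected family $U(E,F)$ of stability conditions. Its members with $\phi(F)>\phi(E)$ are split.

The mutated pair is $(F,G)$, where $0\to F^h\to G\to E\to0$ is the universal extension. All proper subobjects of $G$ lie in $F^h$, so $G$ is stable when $\phi(F)<\phi(E)$. In that case take $\phi(F)<\theta<\phi(G)$. The heart $\mathcal P((\theta,\theta+1])$ contains $F[1]$ and $G$, and $\operatorname{Hom}^*(F[1],G)$ lies in degree $1$. So this heart is their extension closure. Thus $U(E,F)$ meets a rotation of $U(F[1],G)$. ∎

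We can now state the main result. It is proved in Section 6.

**Theorem 3.4.** *Let $\mathcal T\subset\mathcal D$ be generated by an exceptional collection. Then every connected component of $\operatorname{Stab}(\mathcal T)$ contains a split stability condition. In particular, $\operatorname{Stab}(\mathcal D)$ is connected.*

### 3.3. Two consequences

**Corollary 3.5.** *The manifold $\operatorname{Stab}(D^b\mathrm{Coh}(\mathbb P^2))$ is contractible. It is the union of the geometric and the algebraic stability conditions.*

*Proof.* Both statements hold for the principal component [Li17], and by Theorem 3.4 there is no other. ∎

**Corollary 3.6.** *For every $\sigma\in\operatorname{Stab}(\mathcal D)$ and $G\in\mathcal D$ there is a constant $c$ with $\hom^0(G,F)\le c\,m_\sigma(F)$ for all $F$. The stack of $\sigma$-semistable objects of fixed class and phase is algebraic and has a proper good moduli space.*

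*Proof.* A split stability condition has finitely many stable objects up to shift. So the bound holds for it, by subadditivity along Jordan–Hölder filtrations. Bridgeland's generalized metric [Bri07, §8] is finite on each connected component, so the masses for any two points of a component have bounded ratio. Theorem 3.4 now gives the bound for every $\sigma$. By [HLR25], this bound implies the second assertion for any smooth proper dg category over $\mathbb C$. ∎

## 4. Splitting off an exceptional object

**Proposition 4.1.** *Let $\sigma\in\operatorname{Stab}(\mathcal T)$, and let $E\in\mathcal T$ be a semistable exceptional object satisfying (1.1). Suppose that $\mathcal B=E^\perp$ is non-zero. Then $\sigma$ can be joined by a path to a stability condition glued along $\langle\mathcal B,E\rangle$.*

*Proof.* **Step 1: One deformation.** Choose $\theta$ with
$$\max\{\phi(E)-1,\ \phi^+(SE)-2\}<\theta<\phi(E),$$
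and put $\mathcal H=\mathcal P((\theta,\theta+1])$. We construct a path $\sigma_t$, $t\ge0$, starting at $\sigma$ and keeping the heart $\mathcal H$. Along it, $E$ will be stable for $t>0$, and
$$\phi_t(E)\to\theta+1,\qquad \phi_t^+(SE)\le\max\{\phi^+(SE),\theta+1\}. \tag{4.1}$$

For this step, rotate so that $\theta=0$. Let $F$ be semistable with phase sufficiently close to $0$. Then $\operatorname{Hom}^p(E,F)=0$ for $p\le0$. For $p\ge2$ we have $\operatorname{Hom}^p(E,F)=\operatorname{Hom}(F[p],SE)^*=0$. Hence $-\chi(E,F)\ge0$. By Lemma A.1, the central charges
$$Z_t=Z-t\,\chi(E,-)$$
lift to a path $\sigma_t$ with constant heart $\mathcal H$.

For $G\in\mathcal H$, the same reasoning gives $\operatorname{Hom}^p(E,G)=0$ unless $p\in\{0,1\}$. So $\operatorname{Hom}(E,G)=0$ implies $\chi(E,G)\le0$, and hence
$$\arg Z_t(G)\le\arg Z(G). \tag{4.2}$$
This applies to every proper subobject of $E$, because $\operatorname{End}(E)=\mathbb C$. Meanwhile $Z_t(E)=Z(E)-t$. So $E$ is stable for $t>0$, and $\phi_t(E)\to1$.

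The object $SE[-1]$ lies in $\mathcal P({<}1)$. Let $H\in\mathcal H$ be its truncation to positive phases. Then
$$\operatorname{Hom}(E,H)=\operatorname{Hom}(E,SE[-1])=\operatorname{Hom}^1(E,E)^*=0.$$
So (4.2) applies to every subobject of $H$, and $\phi_t^+(H)\le\phi^+(H)$ if $H\ne0$. This proves (4.1).

**Step 2: Iteration.** By (4.1), after one deformation we may assume that $E$ is stable and that $\phi^+(SE)<\phi(E)+1$. Now choose $\theta$ with
$$\max\{\phi(E)-\tfrac12,\ \phi^+(SE)-1\}<\theta<\phi(E).$$
Then $\operatorname{Hom}^p(E,G)=0$ for all $G\in\mathcal H$ and $p\ne0$. Consequently $\mathcal B$ is closed under taking cohomology with respect to $\mathcal H$, and $\mathcal B\cap\mathcal H$ is a Serre subcategory of $\mathcal H$. So $\mathcal B$ is closed under taking HN factors, and $\sigma$ restricts to a stability condition $\sigma_{\mathcal B}$ on it.

The deformation of Step 1 changes neither $\mathcal H$ nor $Z|_{\mathcal B}$. So it leaves $\sigma_{\mathcal B}$ unchanged. For large $t$ it raises $\phi(E)$ by more than $\frac13$, and by (4.1) it preserves the inequality $\phi^+(SE)<\phi(E)+1$.

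After finitely many repetitions, (3.1) holds. At that point $E$ and all $\sigma_{\mathcal B}$-semistable objects are semistable with their given phases. So we have reached the glued stability condition. ∎

## 5. Cone decompositions induced by the anticanonical curve

### 5.1. Truncations of a pushforward

**Lemma 5.1.** *Let $V\in D^b(C)$ be simple. Let $A\to\mathcal IV\to B$ be a triangle in $\mathcal T$ with $\operatorname{Hom}^p(A,B)=0$ for all $p\le0$. Complete the adjoint of the first map to a triangle*
$$\mathcal RA\xrightarrow{u}V\xrightarrow{v}M\xrightarrow{w}\mathcal RA[1].$$
*Then one of the following holds:*

1. *$M=0$ and $A$ is exceptional.*
2. *$M$ is simple and $\operatorname{Hom}^*(A,B)=0$.*

*Proof.* The hypothesis says that the map
$$\rho_p:\operatorname{Hom}^p(A,A)\to\operatorname{Hom}^p(\mathcal RA,V),\qquad f\mapsto u\circ\mathcal Rf,$$
is bijective for $p\le0$ and injective for $p=1$.

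**Step 1: A comparison map.** Define
$$\epsilon_i:\operatorname{Hom}^i(\mathcal RA,M)\to\operatorname{Hom}^{-i}(A,A)^*,\qquad g\mapsto\partial(w\circ g).$$
We claim that $\epsilon_0$ is injective and that $\epsilon_i$ is bijective for $i\le-1$.

Let $i\le0$. Since $\rho_i$ is surjective, $w_*$ identifies $\operatorname{Hom}^i(\mathcal RA,M)$ with the kernel of $u_*$ on $\operatorname{Hom}^{i+1}(\mathcal RA,\mathcal RA)$. By (2.1), the kernel of $\partial$ on that space is the image of $\mathcal R$. The two kernels meet trivially, because $\rho_{i+1}$ is injective. For $i\le-1$ they are complementary, because $\rho_{i+1}$ is bijective. For $i\le-1$ the map $\partial$ is also surjective, by (2.1) and the injectivity of $\rho_{i+2}$. This proves the claim.

Identify $\operatorname{Hom}^{i+1}(V,\mathcal RA)$ with $\operatorname{Hom}^{-i}(\mathcal RA,V)^*$ by Serre duality. Cyclicity of the trace gives
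$$\epsilon_i\circ u^*=\pm\,\rho_{-i}^*\circ w_*\qquad\text{on }\operatorname{Hom}^i(V,M). \tag{5.1}$$

If $M=0$, the claim gives $\operatorname{Hom}^p(A,A)=0$ for $p\ge1$. For $p\le0$ we have $\operatorname{Hom}^p(A,A)\cong\operatorname{Hom}^p(V,V)$. So $A$ is exceptional. From now on assume $M\ne0$.

**Step 2: $M$ is simple.** Consider the exact sequence
$$\operatorname{Hom}^{-1}(V,M)\xrightarrow{u^*}\operatorname{Hom}^{-1}(\mathcal RA,M)\to\operatorname{End}(M)\to\operatorname{Hom}(V,M)\xrightarrow{u^*}\operatorname{Hom}(\mathcal RA,M).$$
Put $e=0$ if $v\ne0$, and $e=1$ if $v=0$. By (5.1), the last map has the same kernel as $w_*$. This kernel is $\mathbb Cv$, which has dimension $1-e$.

Next, $w_*:\operatorname{Hom}^{-1}(V,M)\to\operatorname{Hom}(V,\mathcal RA)$ is injective with cokernel of dimension $e$. Since $\rho_1^*$ is surjective, (5.1) shows that the first map of the sequence has cokernel of dimension at most $e$. Hence $\dim\operatorname{End}(M)\le1$. So $M$ is simple, and that cokernel has dimension exactly $e$.

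**Step 3: Semiorthogonality.** Both $M$ and $V$ have no negative self-extensions. So the maps $u^*$ and $w_*$ on $\operatorname{Hom}^i(V,M)$ are bijective for $i\le-2$. By (5.1), $\rho_p$ is bijective for $p\ge2$.

For $i=-1$, both maps are injective with cokernel of dimension $e$. Hence $\hom^1(A,A)=\hom^1(\mathcal RA,V)$, and $\rho_1$ is bijective too. Since all $\rho_p$ are bijective, $\operatorname{Hom}^*(A,B)=0$. ∎

### 5.2. General simple objects

Fix $\sigma\in\operatorname{Stab}(\mathcal T)$, and put $\phi^+(0)=-\infty$. A simple object $V\in D^b(C)$ is *regular* if the following holds for every semistable $F\in\mathcal T$:
$$\phi(F)>\phi^+(\mathcal IV)\ \Longrightarrow\ \text{all HN factors of }\mathcal RF\text{ have phase at least }\psi(V). \tag{5.2}$$
Regularity is invariant under shifts. It implies $\mathcal IV\ne0$, since $\mathcal R$ does not vanish identically on $\mathcal T$.

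**Lemma 5.2.** *All simple objects that are not regular have the same slope.*

*Proof.* Suppose that $F$ violates (5.2) for $V$. Then $\operatorname{Hom}^p(\mathcal RF,V)=0$ for all $p\le0$. So an HN factor of $\mathcal RF$ of phase less than $\psi(V)$ must have phase $\psi(V)-k$ for some integer $k\ge1$.

Suppose that $V'$ is also not regular, with $\psi(V)<\psi(V')<\psi(V)+1$. Let $F'$ and $k'\ge1$ be the corresponding data. Then $\operatorname{Hom}(\mathcal RF,V'[-k])\ne0$ and $\operatorname{Hom}(\mathcal RF',V[1-k'])\ne0$. By adjunction,
$$\phi^+(\mathcal IV)<\phi(F)\le\phi^+(\mathcal IV')-1,\qquad \phi^+(\mathcal IV')<\phi(F')\le\phi^+(\mathcal IV).$$
These inequalities contradict each other. ∎

We call $V$ *general* if it is a regular shifted stable bundle that is not isomorphic to $\mathcal RF$ for any $F\in\mathcal T$. The last condition excludes only countably many objects, because $K_0(\mathcal T)$ is countable.

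### 5.3. The phases along a Harder–Narasimhan filtration

Let $V$ be general. Write the HN filtration of $\mathcal IV$ as
$$0=F_0\to F_1\to\dots\to F_m=\mathcal IV,$$
with factors $A_1,\dots,A_m$. Let $B_i$ be the cone of $F_i\to\mathcal IV$, and let $M_i$ be the cone of its adjoint $\mathcal RF_i\to V$. Thus $M_0=V$ and $M_m=TV$, and there are triangles
$$\mathcal RA_i\to M_{i-1}\to M_i. \tag{5.3}$$
Since $V$ is general, no $M_i$ vanishes. By Lemma 5.1, each $M_i$ is simple and $\operatorname{Hom}^*(F_i,B_i)=0$.

**Proposition 5.3.**

1. *We have $\psi(V)<\psi(M_1)\le\dots\le\psi(M_m)<\psi(V)+2$. The equality $\psi(M_{i-1})=\psi(M_i)$ implies $M_{i-1}\cong M_i$.*
2. *We have $\chi(A_1,A_1)=\chi_C(M_0,M_1)$ and $\chi(A_m,A_m)=\chi_C(M_{m-1},M_m)$.*

*Proof.* (1) We first show that
$$\hom^p(A_i,A_i)\le\hom^p(\mathcal RA_i,M_{i-1})\qquad\text{for }p=0,1. \tag{5.4}$$
Use the triangle $A_i\to B_{i-1}\to B_i$. By the ordering of the phases, $\operatorname{Hom}^p(A_i,A_i)$ injects into $\operatorname{Hom}^p(A_i,B_{i-1})$. By (2.4), the kernel of
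$$\operatorname{Hom}^p(A_i,B_{i-1})\to\operatorname{Hom}^p(\mathcal RA_i,M_{i-1})$$
is a quotient of $\operatorname{Hom}^{1-p}(F_{i-1},A_i)^*$. For $p=1$ this space vanishes by the ordering of the phases. For $p=0$ it vanishes because $\operatorname{Hom}(F_{i-1},B_i)=0$ and $\operatorname{Hom}^1(F_{i-1},B_{i-1})=0$. This proves (5.4).

Suppose that $\psi(M_i)\le\psi(M_{i-1})$ and $M_i\not\cong M_{i-1}$. Then $\operatorname{Hom}^p(M_{i-1},M_i)=0$ for $p\le0$. So (5.3) gives
$$\mathcal RA_i\cong M_{i-1}\oplus M_i[-1].$$
By Serre duality, the second summand contributes nothing to the right side of (5.4). Hence $\operatorname{End}(A_i)=\mathbb C$ and $\hom^1(A_i,A_i)\le1$. Lemma B.2 now gives $M_i\cong M_{i-1}$, a contradiction.

Next suppose that $M_1\cong V$. The map $V\to M_1$ is invertible or zero. If it is invertible, then $\mathcal RA_1=0$, contradicting $\operatorname{Hom}(A_1,\mathcal IV)\ne0$. If it is zero, then $\mathcal RA_1\cong V\oplus V[-1]$. This gives $\operatorname{Hom}^{-1}(A_1,A_1)\cong\operatorname{Hom}^{-1}(\mathcal RA_1,V)\ne0$, which is impossible for a semistable object. So the first inequality is strict. The last inequality is Lemma 2.2(1).

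(2) Since $\chi(A_1,B_1)=0$, we have $\chi(A_1,A_1)=\chi_C(\mathcal RA_1,V)=\chi_C(V,M_1)$.

Since $\chi(F_{m-1},A_m)=0$, formula (2.2) gives $\chi(A_m,F_{m-1})=\chi_C(\mathcal RA_m,\mathcal RF_{m-1})$. Subtracting this from $\chi(A_m,\mathcal IV)=\chi_C(\mathcal RA_m,V)$ yields
$$\chi(A_m,A_m)=\chi_C(\mathcal RA_m,M_{m-1})=\chi_C(M_{m-1},M_m).\qquad∎$$

**Proposition 5.4.** *Suppose that $\sigma$ is generic, $V$ is general and $\chi(A_1,A_1)>0$. Then $\mathcal T$ contains a semistable exceptional object $E$ with $\phi^+(SE)<\phi(E)+1$.*

*Proof.* Put $\alpha=\phi(A_1)$. By Proposition 5.3 we have $0<\psi(M_1)-\psi(V)<1$. So by (5.3), the HN factors of $\mathcal RA_1$ have phases in $(\psi(V)-1,\psi(V)]$. They do not all have phase $\psi(V)$, since $\chi_C(\mathcal RA_1,V)>0$.

Let $N$ be a stable quotient of the last of these factors. Then
$$\psi(N)<\psi(V),\qquad \operatorname{Hom}(\mathcal RA_1,N)\ne0,\qquad \chi_C(\mathcal RA_1,N)\le0.$$
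The second statement gives $\phi^+(\mathcal IN)\ge\alpha$. The first statement and (5.2) give $\phi^+(\mathcal IN)\le\alpha$.

Let $E$ be the first HN factor of $\mathcal IN$, and let $B$ be the cone of $E\to\mathcal IN$. Since $E$ has phase $\alpha$ and $\sigma$ is generic, $[E]$ is a positive multiple of $[A_1]$. Therefore
$$\chi(E,B)=\chi_C(\mathcal RE,N)-\chi(E,E)<0.$$
This excludes case (2) of Lemma 5.1. Hence $E$ is exceptional, and the adjoint map $\mathcal RE\to N$ is an isomorphism. So $E\to\mathcal IN$ is the unit of the adjunction, and (2.3) gives $B\cong SE[-1]$. Since $\phi^+(B)<\alpha$, the proposition follows. ∎

## 6. Proof of Theorem 3.4

It remains to find the object to which Proposition 4.1 applies.

**Proposition 6.1.** *Let $\sigma\in\operatorname{Stab}(\mathcal T)$ be generic. Then at least one of the pairs $(\mathcal T,\sigma)$ and $(\mathcal T^\vee,\sigma^\vee)$ has a semistable exceptional object satisfying (1.1).*

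*Proof.* Call $V$ *very general* if $V$ is general for $\sigma$ and $V^\dagger$ is general for $\sigma^\vee$. On objects, $V\mapsto V^\dagger$ agrees with an anti-equivalence, so it permutes the slopes. By Lemma 5.2, all but finitely many slopes contain very general objects.

**Case 1: For some very general $V$, either $\mathcal IV$ is not semistable or $\chi(\mathcal IV,\mathcal IV)>0$.**

We use the notation of Section 5.3. If $m=1$, Proposition 5.4 applies. So let $m\ge2$. By Proposition 5.3, the numbers
$$d=\psi(M_1)-\psi(M_0),\qquad d'=\psi(M_m)-\psi(M_{m-1})$$
satisfy $d>0$, $d'\ge0$ and $d+d'<2$.

We claim that $d'>0$. Since $0<d<2$, the numerical class $[\mathcal RA_1]=[M_0]-[M_1]$ is non-zero. By Lemma 2.2(2), $A_m^\vee$ is the first HN factor of $\mathcal I^\vee(V^\dagger)$. So the same argument shows that $\mathcal RA_m$ has non-zero numerical class. If $d'$ were zero, then $M_{m-1}\cong M_m$ and this class would vanish. This proves the claim.

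Hence $d$ or $d'$ lies in $(0,1)$. By Proposition 5.3(2), either $\chi(A_1,A_1)>0$ or $\chi(A_m^\vee,A_m^\vee)>0$. Proposition 5.4 applies to $(\sigma,V)$ in the first case and to $(\sigma^\vee,V^\dagger)$ in the second.

**Case 2: For every very general $V$, the object $\mathcal IV$ is semistable and $\chi(\mathcal IV,\mathcal IV)\le0$.**

The Euler form on $K_0(\mathcal T)$ is non-degenerate, so $[\mathcal IV]$ depends only on the numerical class of $V$. By continuity, $\chi(\mathcal IN,\mathcal IN)\le0$ for every simple $N$.

Moreover $[\mathcal IN]\ne0$ for every simple $N$. Otherwise all classes $[\mathcal RF]$ would be numerically proportional to $[N]$, and $\chi$ would be symmetric on $K_0(\mathcal T)$ by (2.2). An exceptional basis would then be orthonormal, so $\chi$ would be positive definite. This contradicts $\chi(\mathcal IV,\mathcal IV)\le0$, because a semistable object has non-zero class.

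**Claim.** *Let $F$ and $G$ be semistable with $\phi(G)\ge\phi(F)$. If $\operatorname{Hom}^p(\mathcal RG,\mathcal RF)\ne0$ for some $p<0$, then $\phi(G)=\phi(F)$ and $\chi(F,F)\le0$.*

*Proof of the claim.* Let $s=\psi^-(\mathcal RG)$, and let $N$ be a simple object of phase $s$. The hypothesis gives $\psi^+(\mathcal RF)\ge s+1$. Choose very general objects $V_\pm$ with
$$\psi(V_-)<s<\psi(V_+)<\psi(V_-)+1.$$
We also require that $TV_-$ has a different slope from the first HN factor of $\mathcal RF$.

Since $\operatorname{Hom}(\mathcal RG,V_+)\ne0$, we have $\phi(G)\le\phi(\mathcal IV_+)$. By Lemma 2.2(1), $\psi(TV_-[-1])<s+1$. So $TV_-[-1]$ maps non-trivially to $\mathcal RF[-k]$ for some $k\ge0$. Lemma 2.2(2) then gives $\phi(\mathcal IV_-)\le\phi(F)$.

Finally, $\operatorname{Hom}(\mathcal R\mathcal IV_+,V_+)\ne0$ and $\psi(V_+)<\psi(V_-[1])$. Regularity of $V_-[1]$ therefore gives $\phi(\mathcal IV_+)\le\phi(\mathcal IV_-)+1$. Altogether,
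$$\phi(\mathcal IV_-)\le\phi(F)\le\phi(G)\le\phi(\mathcal IV_+)\le\phi(\mathcal IV_-)+1.$$

Let $\psi(V_\pm)$ tend to $s$. The directions of both $Z(\mathcal IV_\pm)$ converge to the direction of $Z(\mathcal IN)$, which is non-zero because $\sigma$ is generic. So $\phi(\mathcal IV_+)-\phi(\mathcal IV_-)$ tends to $0$ modulo $2$. As it lies in $[0,1]$, it tends to $0$.

It follows that $\phi(F)=\phi(G)$ and that $Z(F)$ is a positive multiple of $Z(\mathcal IN)$. By genericity, $[F]$ is proportional to $[\mathcal IN]$. Hence $\chi(F,F)\le0$, which proves the claim.

We now use the following part of (2.1):
$$\operatorname{Hom}^{1-p}(\mathcal RG,\mathcal RF)\to\operatorname{Hom}^p(F,G)^*\to\operatorname{Hom}^{2-p}(G,F)\xrightarrow{\mathcal R}\operatorname{Hom}^{2-p}(\mathcal RG,\mathcal RF).$$
Together with the claim, it has two consequences.

(a) If $F$ and $G$ are semistable and $\phi(G)>\phi(F)$, then $\operatorname{Hom}^p(F,G)=0$ for $p\ge2$. Replacing $G$ by $G[1]$, we get the same vanishing for $p\ge3$ when the phases are equal.

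(b) If $F$ and $G$ are stable of equal phase and $\chi(F,F)>0$, then $\operatorname{Hom}^2(F,G)=0$. Indeed, for $p=2$ the first term of the sequence vanishes by the claim. The last map is injective, because $\operatorname{Hom}(G,F)$ is zero or spanned by an isomorphism, and $\mathcal RF\ne0$.

Take any exceptional object $E_0\in\mathcal T$. Let $A$ be its first HN factor and $B$ the cone of $A\to E_0$. Then $\operatorname{Hom}(A,B)=0$, and $\operatorname{Hom}^2(B,A)=0$ by (a). Lemma B.1 gives $\operatorname{Hom}^1(A,A)=0$. By (a) again, $\operatorname{Hom}^p(A,A)=0$ for $p\ge3$. Hence $\chi(A,A)>0$.

Let $E$ be a stable factor of $A$. By genericity, $\chi(E,E)>0$. By (a) and (b), $\chi(E,E)=1-\hom^1(E,E)$. So $E$ is exceptional.

For every stable $G$ with $\phi(G)\ge\phi(E)$, statements (a) and (b) give
$$\operatorname{Hom}(G[2],SE)=\operatorname{Hom}^2(E,G)^*=0.$$
Therefore $\phi^+(SE)<\phi(E)+2$. ∎

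*Proof of Theorem 3.4.* We argue by induction on the rank of $K_0(\mathcal T)$. In rank one, every stability condition is split.

Suppose that the rank is at least two, and choose a generic $\sigma$ in the given component. The assertion is invariant under duality. So by Proposition 6.1 we may assume that $\sigma$ has a semistable exceptional object $E$ satisfying (1.1). By Proposition 4.1, the component contains a stability condition glued from $E$ and some $\sigma_{\mathcal B}\in\operatorname{Stab}(E^\perp)$.

The category $E^\perp$ is generated by an exceptional collection and has smaller rank. By induction there is a path from $\sigma_{\mathcal B}$ to a split stability condition on $E^\perp$. First raise the phase of $E$, which preserves (3.1), and then glue along this path as in Remark 3.2. The endpoint is a split stability condition on $\mathcal T$.

For $\mathcal T=\mathcal D$, connectedness now follows from Lemma 3.3. ∎

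## Appendix A. Deforming the real part of the central charge

We use the effective form of Bridgeland's deformation theorem [Bay19, Theorem 1.2]. Let $Q$ be a quadratic form on $K_0(\mathcal T)_{\mathbb R}$ that is non-negative on all $\sigma$-semistable classes. Consider a path of central charges that starts at $Z$ and along which $Q$ is negative definite on every kernel. The theorem states that this path lifts to a path in $\operatorname{Stab}(\mathcal T)$ starting at $\sigma$.

**Lemma A.1.** *Let $\lambda:K_0(\mathcal T)\to\mathbb R$ be additive, and let $0<\varepsilon<\frac12$. Suppose that $\lambda(F)\ge0$ for all $\sigma$-semistable $F$ with $|\phi(F)|<\varepsilon$. Then $Z_t=Z+t\lambda$, $t\ge0$, lifts to a path starting at $\sigma$ along which $\mathcal P_t((0,1])$ is constant.*

*Proof.* Fix $t_0>0$ and a Euclidean norm, and put
$$Q(x)=a\,(\operatorname{Im}Z(x))^2+b\,\operatorname{Re}Z(x)\operatorname{Re}Z_{t_0}(x)-\|x\|^2.$$
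Suppose that $F$ is semistable with phase at distance less than $\varepsilon$ from an integer. Then
$$\operatorname{Re}Z(F)\operatorname{Re}Z_{t_0}(F)\ge\cos^2(\pi\varepsilon)\,|Z(F)|^2.$$
By the support property, $Q(F)\ge0$ for all such $F$ once $b$ is large. All other semistable objects satisfy $|\operatorname{Im}Z(F)|\ge\sin(\pi\varepsilon)|Z(F)|$, so $Q(F)\ge0$ for them once $a$ is large.

For $0\le t\le t_0$ and $x\in\ker Z_t$, we have $Q(x)=-b\,t(t_0-t)\lambda(x)^2-\|x\|^2$. This is negative definite, so the path lifts.

It remains to compare two slicings $\mathcal P$ and $\mathcal P'$ on the path at distance less than $\delta<\frac14$. Let $F\in\mathcal P((0,1])$. Its $\mathcal P'$-truncation $F_+$ to phases greater than $1$ is an extension of $F$ by an object of $\mathcal P'({\le}0)$. So $F_+\in\mathcal P((1-\delta,1])$ and $\operatorname{Im}Z(F_+)\ge0$. But $F_+\in\mathcal P'((1,1+\delta])$, and the imaginary part of the central charge is constant along the path. Hence $F_+=0$.

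Similarly, the $\mathcal P'$-truncation of $F$ to phases at most $0$ lies in both $\mathcal P((0,\delta])$ and $\mathcal P'((-\delta,0])$, so it vanishes. One heart is thus contained in the other, and they agree. ∎

## Appendix B. Objects with few deformations

The first lemma is due to Mukai [Muk87].

**Lemma B.1.** *Let $A\to F\to B$ be a triangle with $\operatorname{Hom}(A,B)=0$ and $\operatorname{Hom}^2(B,A)=0$. Then $\hom^1(A,A)\le\hom^1(F,F)$.*

*Proof.* By the first hypothesis, $\operatorname{Hom}^1(A,A)$ injects into $\operatorname{Hom}^1(A,F)$. The composite of this injection with the connecting map to $\operatorname{Hom}^2(B,F)$ factors through $\operatorname{Hom}^2(B,A)=0$. So its image lies in the image of $\operatorname{Hom}^1(F,F)$. ∎

**Lemma B.2.** *Let $G\in\mathcal D$ satisfy $\operatorname{End}(G)=\mathbb C$ and $\hom^1(G,G)\le1$. Suppose that $j^*G\cong N\oplus N'$, where $N$ and $N'$ are simple and $\psi(N')\le\psi(N)-1$. Then $N'\cong N[-1]$.*

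*Proof.* Let $H^i$ be the cohomology sheaves of $G$. Consider the spectral sequence
$$E_2^{p,q}=\bigoplus_i\operatorname{Ext}^p(H^i,H^{i+q})\ \Rightarrow\ \operatorname{Hom}^{p+q}(G,G).$$
Since $X$ is a surface, the term $E_2^{1,0}$ survives. So each sheaf $H=H^i$ satisfies $\hom^1(H,H)\le1$.

Let $H_0\subset H$ be the largest subsheaf supported on the union of $C$ and a finite set. Then $H_0$ has no non-zero maps to $H/H_0$ or to $(H/H_0)(-C)$. By Serre duality and Lemma B.1, $\hom^1(H_0,H_0)\le1$. Write $c_1(H_0)=nC$. Riemann–Roch gives
$$\hom^1(H_0,H_0)=\hom^0(H_0,H_0)+\hom^2(H_0,H_0)+n^2C^2.$$
If $H_0\ne0$, the right side is at least $2$: for $n>0$ use $C^2\ge1$, and for $n=0$ use $\hom^2(H_0,H_0)\ge1$. Hence $H_0=0$.

It follows that each $j^*H^i$ is a sheaf, and that it is non-zero whenever $H^i\ne0$. These are the cohomology sheaves of $j^*G$. The objects $N$ and $N'$ lie in different degrees, because their phases differ by at least $1$. So $G$ has exactly two non-zero cohomology sheaves $H^a$ and $H^b$, with $a<b$, and
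$$N\cong j^*H^a[-a],\qquad N'\cong j^*H^b[-b].$$

Since $G$ is indecomposable, $\operatorname{Ext}^{b-a+1}(H^b,H^a)\ne0$. Thus $b=a+1$, and Serre duality gives a non-zero map $H^a\to H^b(-C)$. Its image does not have finite support, so its support meets $C$. Divide the map by the equation of $C$ as often as possible. This process terminates by Krull's intersection theorem. We obtain a non-zero map $j^*H^a\to j^*H^b(-kC)$ for some $k\ge1$. Therefore
$$\psi(j^*H^a)\le\psi(j^*H^b(-kC))\le\psi(j^*H^b).$$

The hypothesis on $\psi(N')$ says that $\psi(j^*H^b)\le\psi(j^*H^a)$. So equality holds throughout. As $C^2>0$, both restrictions are skyscraper sheaves, and the non-zero map between them is an isomorphism. Hence $N'\cong N[-1]$. ∎
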